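\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\CC{\mathbb C}
\def\RR{\mathbb R}
\def\QQ{\mathbb Q}
\def\HH{\mathbb H}
\def\ZZ{\mathbb Z}
\def\FF{\mathbb F}
\def\om{\omega}
\def\la{\lambda}
\def\be{{\mathbf e}}
\def\tri{\triangleright}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theo}{Theorem}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}

\begin{document}

\title[Fibered hyperbolic five-manifolds with one cusp]
{Half-spin weights and fibered \linebreak hyperbolic five-manifolds with one cusp}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The complement of the figure-eight knot is a hyperbolic manifold with a
single cusp, which fibers over the circle and has the rational homology of
the circle. We construct hyperbolic manifolds of dimension five with these
three properties. They are orientable, and the smallest one has volume
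$7\zeta(3)/2$. Infinitely many of them are complements of a knotted flat
three-manifold in a rational homology five-sphere. The gluings are defined
by a pencil of quadratic forms on the sixteen weights of a half-spin
representation of $\mathfrak{so}_{10}$, and all verifications can be made
by hand.
\end{abstract}

\maketitle

\section{Introduction}

In dimension three, fibered knots supply plenty of hyperbolic manifolds of
finite volume that have one cusp and fiber over the circle. In higher
dimensions each of these two properties is hard to obtain. The question of
the existence of one-cusped manifolds (see \cite{LR}) was answered in
dimension four by Kolpakov and Martelli \cite{KM}. Stover proved that there
are no arithmetic examples in dimension $30$ or more \cite{St}, and as far as
we know no example has been published in any dimension beyond four.
Fibrations can only exist in odd dimensions, because of the Euler
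characteristic. The first ones in dimension five were found by Italiano,
Martelli and Migliorini \cite{IMM}, on a manifold with forty cusps and on a
manifold with two cusps due to Ratcliffe and Tschantz \cite{RT}. The recent
seven-dimensional examples of Guo \cite{Guo} have at least $252$ cusps.

Is there a fibered hyperbolic manifold with only one cusp, in some dimension
greater than three? We show that there is one in dimension five, the first
possible case, and that it is defined by a single formula.

The building block is the right-angled polytope $P\subset\HH^5$ whose
facets correspond to the weights of a half-spin representation of
$\mathfrak{so}_{10}$. We will index these facets by the elements of the field
$\FF_{16}$, in such a way that the translations, and the multiplication by a
primitive fifth root of unity $\xi$, are induced by isometries of $P$. For
$\la\in\FF_4$, let
$$q_\la(x)=\tr(\la x^5),\qquad x\in\FF_{16},$$
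where $\tr$ is the trace from $\FF_4$ to $\FF_2$. Take four copies
$P_{\la,\kappa}$ of $P$, with $\la\in\FF_4-\FF_2$ and $\kappa\in\FF_2$.
Attach the facet $x$ of $P_{\la,\kappa}$ to a facet of $P_{\la^2,\kappa'}$,
where $\kappa'=\kappa+1+q_{\la^2}(x)$, by means of the isometry
\begin{equation}\label{glue}
y\longmapsto \xi^{2\varepsilon}(y+\la x),\qquad
\varepsilon=(-1)^{\kappa+q_\la(x)}.
\end{equation}
The result is the first term of a sequence of complete orientable
hyperbolic manifolds $M_m$, $m\ge 1$, for which we prove the following:

\smallskip
\begin{center}
\begin{tabular}{lll}
{\it Volume} & $7m\,\zeta(3)/2$ & Theorem \ref{one} \\
{\it Number of cusps} & one & Theorem \ref{one} \\
{\it Topology} & smooth fiber bundle over $S^1$ & Theorem \ref{fib} \\
{\it Rational homology}\qquad & that of $S^1$ & Theorem \ref{knot}
\end{tabular}
\end{center}
\smallskip

When $m$ is even the cusp section is the product of a circle with the
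Hantzsche--Wendt manifold $B$. It can be filled in, and $M_m$ appears as the
complement of a copy of $B$ in a rational homology five-sphere. This may be
compared with the situation in dimension four, where Ivan\v{s}i\'c found a
hyperbolic link of five tori in $S^4$ \cite{Iv,Ma1}. Our rational homology
spheres are not simply connected, and we do not obtain a hyperbolic knot in
$S^5$.

\medskip
Two earlier lines of work are closely related to our construction.

\smallskip\noindent{\bf States and moves.} Jankiewicz, Norin and Wise
\cite{JNW} showed how to define Morse functions, in the sense of Bestvina and
Brady \cite{BB}, by coorienting the walls of a right-angled tiling. We use
their method. Our moves are the inner products of the unit normals modulo
two, as are those used by Guo \cite{Guo} in dimension seven. The passage from
collapsible links to a smooth fibration follows \cite{IMM}. What is specific
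here is that the states are quadratic functions. As a result there are only
two links to examine, and the Morse function has a large group of
symmetries.

\smallskip\noindent{\bf The Ratcliffe--Tschantz manifold.} The fiber of the
two-cusped example of \cite{IMM} has Euler characteristic one and five
boundary components, and Martelli \cite{Ma2} described its monodromy as a
pseudo-Anosov homeomorphism. Our fiber has the same invariants. We expect
that it is the same manifold, but we neither prove nor use this. Our model
displays a symmetry of order five of the fiber, which commutes with a
monodromy preserving each boundary component. The composition of these two
maps is a new monodromy, which joins the five components into one cusp.

\section{Sixteen facets and three quadratic forms}

\subsection*{The polytope}

We use the Klein model of $\HH^5$, the unit ball in $\RR^5$, with an
orthonormal basis $\be_i$ indexed by $\ZZ/5$. For each subset
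$S\subset\ZZ/5$ of even cardinality, consider the inequality
$$\sum_{i\notin S}z_i-\sum_{i\in S}z_i\le 1.$$
These sixteen inequalities define the polytope $P$. We recall its main
properties from \cite{PV,RT} (see also \cite{IMM}).

It is right-angled, and its volume is $7\zeta(3)/8$. Two facets are
{\it adjacent}, that is, they meet in $\HH^5$, when the corresponding subsets
differ by two elements. When they differ by four elements the facets are
tangent at infinity. A set of facets has a common point in $\HH^5$ if and
only if they are pairwise adjacent, and we denote by $L$ the simplicial
complex formed by these sets. The ideal vertices are the ten points
$\pm\be_i$. Each of them lies on eight facets, and its horospherical section
is a four-dimensional cube, in which opposite faces come from tangent
facets. The permutations of the coordinates and the even sign changes are
isometries of $P$.

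\subsection*{The field with sixteen elements}

Let $V=\FF_{16}$, let $\xi\in V$ be a primitive fifth root of unity, and let
$\mu=\{1,\xi,\xi^2,\xi^3,\xi^4\}$. The two elements of $\FF_4-\FF_2$ are
$$\om=\xi+\xi^4,\qquad \om^2=\xi^2+\xi^3.$$
The only linear relation over $\FF_2$ between the elements of $\mu$ is that
their sum is zero. So the map $S\mapsto\sum_{i\in S}\xi^i$ identifies the
facets of $P$ with the elements of $V$. The even sign changes become the
translations, while $x\mapsto\xi x$ and $x\mapsto x^2$ are induced by the
permutations $i\mapsto i+1$ and $i\mapsto 2i$ of the coordinates.

We write $\bar x=x^4$. The norm $x\bar x=x^5$ takes values in $\FF_4$, and
the functions $q_\la(x)=\tr(\la x\bar x)$ are quadratic forms over $\FF_2$,
with $q_1+q_\om+q_{\om^2}=0$. Here are their values:
$$\begin{array}{ccccc}
S & \quad x\quad & q_1 & q_\om & q_{\om^2} \\[1mm]
\emptyset & 0 & 0 & 0 & 0 \\
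\ZZ/5-\{i\} & \xi^i & 0 & 1 & 1 \\
\{i-1,i+1\} & \om\xi^i & 1 & 0 & 1 \\
\{i-2,i+2\} & \om^2\xi^i & 1 & 1 & 0
\end{array}$$
In particular, $x$ and $y$ are adjacent exactly when $q_1(x+y)=1$. The
bilinear form $\beta(x,y)=\tr(x\bar y+\bar xy)$ is nondegenerate, and
\begin{equation}\label{polar}
q_\la(y+v)=q_\la(y)+\beta(y,\la v)+q_\la(v).
\end{equation}

\medskip\noindent{\it Definition}. Let $\la=\om$ or $\om^2$. A {\it state} of
type $\la$ is a function $s:V\to\FF_2$ such that $s+q_\la$ is affine.

\medskip
By (\ref{polar}), a state can be written in a unique way as
$s(y)=q_\la(y+v)+\kappa$, with $v\in V$ and $\kappa\in\FF_2$. Hence $V$ acts
freely on the set of states.

\begin{lemm}\label{links}
Let $s$ be a state, and let $A$ be one of the sets $s^{-1}(0)$, $s^{-1}(1)$.
\begin{enumerate}
\item The subcomplex of $L$ spanned by $A$ collapses to a point.
\item For each ideal vertex, the facets through this vertex that belong to
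$A$ span a cone.
\end{enumerate}
\end{lemm}

\begin{proof}
After a translation, $A$ is either $\{0\}\cup\la\mu$ or $\mu\cup\la^2\mu$.
As a family of pairs, each of $\om\mu$ and $\om^2\mu$ is the set of sides of
a pentagon with vertices $\ZZ/5$. Two sides are adjacent in $L$ when they
have a common endpoint, so each of these families spans a cycle of length
five. In the first case we get the cone on such a cycle, with apex $0$.

In the second case, $\mu$ spans a four-dimensional simplex, and a side
$\{j,k\}$ is adjacent to $\xi^i$ if and only if $i\ne j,k$. The link of each
edge of the cycle is therefore a segment, and we can collapse these five
edges away. Then the link of each vertex of the cycle is a full triangle,
and we can collapse these five vertices away. What remains is the simplex.

For (2), the facets through $\pm\be_i$ form an affine hyperplane of $V$, and
the one opposite to $x$ is $x+\xi^i$. This hyperplane is a level set of
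$\beta(\cdot,\xi^i)$, since in terms of subsets $\beta$ is the parity of the
intersection. By (\ref{polar}), $s(x)+s(x+\xi^i)$ equals
$\beta(x,\la\xi^i)$ up to a constant. Since $\la\xi^i\ne 0,\xi^i$, it takes
both values on the hyperplane. So some pair of opposite facets has exactly
one member in $A$, and this member is the apex of a cone.
\end{proof}

\section{The manifolds and their cusps}

\subsection*{States and moves}

The {\it move} attached to the facet $x$ is the function
$$m_x(y)=1+q_1(x+y).$$
It takes the value $1$ at $x$ and at the facets tangent to $x$, and the value
$0$ at the facets adjacent to $x$. Adding a move to a state gives a state of
the other type. More precisely, (\ref{polar}) yields
\begin{eqnarray}
q_\la(y)+m_x(y) &=& q_{\la^2}(y+\la x)+1+q_{\la^2}(x),\label{cross}\\
m_x(y)+m_{x'}(y) &=& \beta(y,x+x')+q_1(x)+q_1(x').\label{two}
\end{eqnarray}

Let $\Omega$ be the set of pairs $(s,h)$, where $h\in\ZZ$ and $s$ is a state,
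of type $\om$ if $h$ is even and of type $\om^2$ if $h$ is odd. Take a copy
of $P$ for each element of $\Omega$. We call it a {\it tile}, and we call $h$
its {\it height}. Along the facet $x$, glue by the identity the tiles
$$(s,h)\qquad{\rm and}\qquad r_x(s,h)=\big(s+m_x,\;h+(-1)^{s(x)}\big).$$
Denote the resulting space by $X$.

Since $m_x(x)=1$, each $r_x$ is an involution. If $x$ and $y$ are adjacent
then $m_x(y)=m_y(x)=0$, so $r_x$ and $r_y$ commute. Thus the reflection group
$W$ of $P$ acts on $\Omega$, and $X=(\Omega\times\HH^5)/W$. If
$x_1,\ldots,x_k$ are pairwise adjacent, the moves $m_{x_i}$ are linearly
independent, because $m_{x_i}(x_j)=\delta_{ij}$. So the stabilizers in $W$ of
the points of $\HH^5$ act freely on $\Omega$, and $X$ is a complete
hyperbolic manifold. We orient it by giving the tile $(s,h)$ the sign
$(-1)^h$.

The $2^k$ tiles around a face $x_1\cap\cdots\cap x_k$ of the tile $(s,h)$
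have heights
\begin{equation}\label{heights}
h+\sum_{i\in I}(-1)^{s(x_i)},\qquad I\subset\{1,\ldots,k\}.
\end{equation}
In particular, exactly one of them is the highest.

\subsection*{Symmetries}

A transformation $\alpha(y)=\xi^jy^{2^k}+v$ of $V$ is induced by an isometry
of $P$. For any integer $l\equiv k$ modulo $2$, we can use this isometry to
map each tile $(s,h)$ to the tile $(s\circ\alpha^{-1},h+l)$. This is
compatible with the gluings, and defines an isometry of $X$.

With $j=k=l=0$ we get an action of $V$, which preserves the orientation and
the heights. This action is free. Indeed, a translation that fixes a point
preserves the highest tile containing that point, hence fixes a state. So
$$Y=X/V$$
is a complete oriented hyperbolic manifold. It has two tiles of each height,
which we always represent by the states $q_\la+\kappa$, $\kappa\in\FF_2$. By
(\ref{cross}), when we leave such a tile through the facet $x$, the height
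changes by $(-1)^{\kappa+q_\la(x)}$, the constant $\kappa$ changes by
$1+q_{\la^2}(x)$, and the facets are relabelled by
\begin{equation}\label{relabel}
y\longmapsto y+\la x.
\end{equation}
Since $(q_\om,q_{\om^2})$ takes all four values, each tile is a neighbour of
the two tiles just above it. Hence $Y$ is connected.

We will use four isometries of $Y$:
$$\begin{array}{lcccc}
 & \quad\varphi\quad & \quad\rho\quad & \quad\iota\quad & \quad\tau\quad \\[1mm]
{\rm image\ of\ the\ facet}\ y\qquad & y & \xi y & \bar y & \sqrt y \\
{\rm change\ of\ height} & 2 & 0 & 0 & 1
\end{array}$$
Note that $\varphi$ commutes with the other three, that $\tau^2=\iota\varphi$,
and that $\rho$ and $\iota$ generate a dihedral group $D$ of order ten, which
is normalized by $\tau$. Both $\varphi$ and $\rho$ preserve the orientation.
An isometry that shifts the heights generates a group acting freely and
properly, so we can define the oriented hyperbolic manifolds
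$$N=Y/\langle\varphi\rangle,\qquad
M_m=Y/\langle\rho\varphi^m\rangle\quad (m\ge 1).$$
They are made of $4$ and $4m$ tiles, respectively. If we multiply by
$\xi^{2h}$ the labels of the facets in the tiles of height $h$, the new labels
are invariant under $\rho\varphi$, and (\ref{relabel}) turns into the
description (\ref{glue}) of $M_1$.

\subsection*{The cusps}

Remove from $P$ small horoballs of equal size around the ideal vertices. We
get a compact polytope $\bar P$, and manifolds with boundary $\bar X$,
$\bar Y$, $\bar N$, $\bar M_m$. Their boundaries are flat and tiled by cubes.
Recall that the {\it Hantzsche--Wendt manifold} $B$ is the closed orientable
flat three-manifold with holonomy group $\ZZ/2\times\ZZ/2$.

\begin{prop}\label{cusps}
The boundary of $\bar Y$ has five components, cyclically permuted by $\rho$.
Each of them is preserved by $\varphi$, and is a product $B\times\RR$ on
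which $\varphi^2$ acts as a translation of the second factor.
\end{prop}

\begin{proof}
The gluings preserve each pair $\pm\be_i$ of ideal vertices, and $\rho$
permutes these five pairs cyclically. So it is enough to study the part of the
boundary that comes from $\pm\be_0$. In $\bar N$ this part consists of eight
cubes.

The facets through $\be_0$ form a linear hyperplane $H\subset V$, which is
also the stabilizer of $\be_0$ in $V$. After rescaling, we identify the
section at $\be_0$ with the cube $K=[-\frac12,\frac12]^4$, with coordinates
$u_1,\ldots,u_4$, as follows:
$$\begin{array}{lcccc}
k & \quad 1\quad & \quad 2\quad & \quad 3\quad & \quad 4\quad \\[1mm]
{\rm facet}\ u_k=1/2 & 0 & \om & \om\xi^2 & \om^2\xi \\
{\rm facet}\ u_k=-1/2\qquad & 1 & \om^2 & \om\xi^3 & \om^2\xi^4 \\
{\rm values\ of}\ q_\om & 0,1 & 0,1 & 0,0 & 1,1
\end{array}$$
The translation by $1$ acts on $K$ as $u\mapsto -u$, and the translation by
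$\om$ as $u\mapsto(u_2,u_1,u_4,u_3)$.

Let $W_0\subset W$ be the reflection group of $K$, and let $w\mapsto m(w)$ be
the homomorphism that sends $r_x$ to $m_x$. Start from the tile $(q_\om,0)$
and develop. We get a covering of a component $T$ of $\partial\bar N$ by
$\RR^4$, in which the cube $wK$ carries the state $q_\om+m(w)$. The deck
group $\Delta$ consists of the isometries $w\circ v$, with $w\in W_0$ and
$v\in H$, for which this state is the translate of $q_\om$ by $v$. By
(\ref{polar}) this means that
\begin{equation}\label{deck}
m(w)=\beta(\cdot,\om v)+q_\om(v).
\end{equation}
The height of the cube $wK$ defines a homomorphism $\eta:\Delta\to 2\ZZ$, and
an element $\gamma\in\Delta$ covers the isometry $\varphi^{\eta(\gamma)/2}$ of
$\bar Y$.

Let us solve (\ref{deck}). Since $m(w)$ is affine, $w$ has even length, and
then (\ref{two}) shows that $\om v\in H$. Hence $v$ belongs to
$H\cap\om^{-1}H=\FF_4$.

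Suppose that $v=0$. Evaluating (\ref{deck}) on $H$, we see that $w$ involves
an even number of reflections in each direction, so that it is the
translation by some vector $2(k_1,k_2,k_3,k_4)$. For $x\in H$ we have
$m_x+m_{x+1}=\beta(\cdot,1)$, so the remaining condition is that
$k_1+k_2+k_3+k_4$ be even. We get a lattice $\Lambda$ of covolume $32$, on
which $\eta=2k_1+2k_2$ by the last line of the table.

For $v=1$ and $v=\om$, formula (\ref{two}) gives the solutions
$w=r_0r_\om$ and $w=r_{\om\xi^2}r_{\om^2\xi^4}$. The corresponding elements
of $\Delta$ are
$$\begin{array}{ll}
\gamma_1(u)=(u_1+1,\;u_2+1,\;-u_3,\;-u_4),\qquad & \eta(\gamma_1)=2,\\[1mm]
\gamma_2(u)=(u_2,\;u_1,\;1-u_4,\;-1-u_3), & \eta(\gamma_2)=0.
\end{array}$$
So $\Delta$ is generated by $\Lambda,\gamma_1,\gamma_2$, and contains
$\Lambda$ with index four. Therefore $T$ contains all the eight cubes. Since
$\eta$ is onto $2\ZZ$, the preimage of $T$ in $\bar Y$ is connected, and is
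equal to $\RR^4/\ker\eta$.

On our generators, hence on all of $\Delta$, the homomorphism $\eta$ is the
increment of $u_1+u_2$. Thus $\RR^4/\ker\eta$ is the product of the line
spanned by $(1,1,0,0)$ with a closed orientable flat three-manifold. Since
$\eta(\Lambda)=\eta(\Delta)$, the holonomy group of the latter is
$\Delta/\Lambda\simeq\ZZ/2\times\ZZ/2$, so it is $B$. Finally, $\varphi^2$ is
covered by $\gamma_1^2$, which is the translation by $(2,2,0,0)$.
\end{proof}

Consequently $\rho\varphi^m$ permutes the five components cyclically, and its
fifth power is $\varphi^{5m}$. We have proved:

\begin{theo}\label{one}
For every $m\ge 1$, $M_m$ is a connected, complete, orientable hyperbolic
five-manifold of volume $7m\,\zeta(3)/2$, with exactly one cusp. If $m$ is
even, the cusp section is $B\times S^1$.
\end{theo}

\section{The fibration}

\subsection*{The dual cubulation}

Combinatorially, $\bar P$ is a simple polytope. By regrouping the simplices
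of the barycentric subdivision of the tiling we get, as in \cite{IMM}, a
decomposition of $\bar X$ into cubes, compatible with its smooth structure.
It has a vertex at the center of each tile, and more generally a $k$-cube for
each face of codimension $k$ of the tiling of $X$. These cubes form a
subcomplex $C$, which is a deformation retract of $\bar X$, and in which the
link of each vertex is $L$. The other cells are the cubes $Q$ dual to the
tiling of $\partial\bar X$, and the prisms $Q\times[0,1]$ that join a cube
$Q\times 0$ of $C$ to the boundary cube $Q\times 1$.

By (\ref{heights}), the height extends to a function $f:C\to\RR$ which is
affine on each cube. We extend it to the prisms by $f(u,r)=f(u,0)+r/4$. Then
$f$ is nonconstant on each edge, and its values at the vertices belong to
$\ZZ\cup(\ZZ+\frac14)$. It is invariant under $V$ and $\rho$, and
$f\circ\varphi=f+2$.

The {\it descending link} of a vertex is the part of its link coming from the
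cells on which $f$ is maximal at that vertex. The {\it ascending link} is
defined similarly. At the center of the tile $(s,h)$, the descending link is
spanned by $s^{-1}(1)$, and the ascending link in $C$ is spanned by
$s^{-1}(0)$. Both are collapsible by Lemma \ref{links}(1). At a boundary
vertex, the descending link in $\partial\bar X$ is a cone by Lemma
\ref{links}(2), and the descending link in $\bar X$ is the cone over the
latter.

\subsection*{A product structure}

Consider $f$ as a function on $\bar Y$, and let
$$\Sigma=f^{-1}(1/2),\qquad R=f^{-1}[1/2,\,5/2],\qquad
R'=R\cap\partial\bar Y.$$
These are compact piecewise linear (PL) manifolds, since no vertex lies on the
levels $1/2$ and $5/2$.

\begin{lemm}\label{product}
The triple $(R,\Sigma,R')$ is PL homeomorphic to
$(\Sigma\times[0,1],\;\Sigma\times 0,\;\partial\Sigma\times[0,1])$.
\end{lemm}

\begin{proof}
We first show that $R$ collapses onto $\Sigma$. Let $\tilde R$ and
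$\tilde\Sigma$ be their preimages in $\bar X$, where the cubes are embedded.
For each cube $Q$ that crosses the level $5/2$, collapse the convex cell
$Q\cap\tilde R$ from its face $Q\cap f^{-1}(5/2)$. This can be done by
decreasing dimension. Outside $\tilde\Sigma$ there remain the cells
$Q\cap\tilde R$ for which the highest vertex of $Q$ lies in $\tilde R$. Those
with a given highest vertex correspond to the simplices of its descending
link, the empty one included. A collapse of this link to a point tells us how
to remove them in pairs, the last pair being the vertex itself and an edge.
Treating the vertices by decreasing height, we collapse $\tilde R$ onto
$\tilde\Sigma$.

Since $V$ acts freely on the vertices, all these choices can be made
equivariantly. After an equivariant subdivision we get a collapse of $R$ onto
$\Sigma$. The same argument, applied in $\partial\bar X$, collapses $R'$ onto
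$\partial\Sigma$.

By the uniqueness of regular neighbourhoods (\cite{Hu}, Chapter II), a compact
PL manifold that collapses onto a codimension zero submanifold of its boundary
is a collar on that submanifold. So $(R,\Sigma)$ is homeomorphic to
$(\Sigma\times[0,1],\Sigma\times 0)$. Likewise $R'$ is a collar on
$\partial\Sigma$ inside the closure of $\partial R-\Sigma$, and by the
uniqueness of collars an isotopy takes it to $\partial\Sigma\times[0,1]$.
\end{proof}

In particular $\bar Y\simeq\Sigma\times\RR$. So $\Sigma$ is connected and
orientable, and by Proposition \ref{cusps} it has five boundary components.

\begin{theo}\label{fib}
The one-cusped hyperbolic manifold $M_m$ fibers smoothly over the circle. The
fiber is the interior of the compact four-manifold $\Sigma$, whose five
boundary components are permuted cyclically by the monodromy.
\end{theo}

\begin{proof}
If we cut $\bar M_m$ along $\Sigma$ we get $f^{-1}[1/2,\,2m+1/2]$, which is a
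PL product by Lemma \ref{product}. So $\bar M_m$ is a PL bundle over the
circle, and its infinite cyclic cover is $\bar Y$, with deck transformation
$\rho\varphi^m$.

To pass to the smooth category we use the following classical facts
\cite{Ce,HM}. A PL manifold of dimension at most five has a smoothing, unique
up to diffeomorphism. A smoothing given near a closed subset extends to the
whole manifold. A smoothing of $\Sigma\times[0,1]$ which is a product near the
two ends is diffeomorphic to a product. So we smooth $\Sigma$, give a bicollar
of $\Sigma$ the product smoothing, and extend it to $\bar M_m$. The resulting
manifold is a smooth bundle over the circle. By uniqueness it is diffeomorphic
to $\bar M_m$ with its original smooth structure.
\end{proof}

\section{Homology and knots}

We now compute the rational homology of $\Sigma$, and the action of the
monodromy. We can replace $\Sigma$ by the cube complex $C'=C/V$, which has the
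same homotopy type. Since all the ascending and descending links in $C'$ are
contractible, we can also replace it by the level set
$\Sigma'=C'\cap f^{-1}(1/2)$ (\cite{BB}, Section 2).

\subsection*{The cells}

A cube of $C'$ is determined by its lowest vertex, and by a simplex in the
ascending link of that vertex. For the two vertices of height $-1$, these
links are spanned by $\{0\}\cup\om^2\mu$ and by $\mu\cup\om\mu$. From the
description given in the proof of Lemma \ref{links}, they have together $16$
vertices, $40$ edges, $40$ triangles, $15$ tetrahedra and one simplex of
dimension four. The same numbers hold at each height. Since a $k$-cube crosses
$k$ half-integral levels,
\begin{equation}\label{euler}
\chi(\Sigma)=16-2\times 40+3\times 40-4\times 15+5=1.
\end{equation}

If we leave a tile of height $-1$ through the facet $x$, then by
(\ref{relabel}) the facet $y$ receives the label
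$$x\tri y=y+\om^2x.$$
This operation commutes with the dihedral group $D$. The forty edges form
seven $D$-orbits, for which we find:
$$\begin{array}{lccccccc}
x & 0 & \om & \om^2 & 1 & 1 & \om & \om \\
y & \om^2 & 1 & \om^2\xi & \xi & \xi^2 & \xi^2 & \om\xi^2 \\[1mm]
x\tri y\qquad & \om^2 & 0 & \om\xi^2 & \om^2\xi^2 & \xi^3 & \om\xi & \om\xi^3 \\
y\tri x & \om & 1 & \om\xi^4 & \om^2\xi^4 & \xi^4 & \om^2\xi^3 & \om\xi^4
\end{array}$$
The forty triangles form six $D$-orbits, of sizes $5,5,5,5,10,10$, with
representatives
$$\begin{array}{lll}
T_1=(0,\om^2\xi^2,\om^2\xi^3),\quad & T_2=(\xi^4,1,\xi),\quad &
T_3=(\xi^3,1,\xi^2),\\[1mm]
T_4=(\om,\xi^2,\xi^3), & T_5=(\om,1,\xi^2), & T_6=(\om,\om\xi^2,\xi^2).
\end{array}$$

\subsection*{The Betti numbers of the fiber}

\begin{prop}\label{betti}
The Betti numbers of $\Sigma$ are $1,0,4,4,0$. The group $H_3(\Sigma,\QQ)$ is
spanned by the five boundary components, whose sum is zero.
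\end{prop}

\begin{proof}
The vertices of $\Sigma'$ correspond to the edges of $C'$ going from height
$0$ to height $1$. We index them by $V$, using the label of the facet in the
lower tile. Then $\Sigma'$ contains two subcomplexes with vertex set $V$: the
union $K^-$ of the two ascending links at height $0$, and the union $K^+$ of
the two descending links at height $1$. Each of them has two contractible
components. Those of $K^-$ are distinguished by the value of $q_\om$, and by
(\ref{cross}) those of $K^+$ are distinguished by the value of $q_1$.

Every edge of $\Sigma'$ lies in exactly one of $K^-$ and $K^+$. So any class
in $H^1(\Sigma',\CC)$ has a representative which vanishes on $K^-$, and which
on $K^+$ is the coboundary of a function $g:V\to\CC$. The class is zero if $g$
is the sum of a function of $q_\om$ and a function of $q_1$. Such sums form a
space of dimension three.

The two-dimensional cells outside $K^-\cup K^+$ are hexagons, cut out of the
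$3$-cubes whose lowest vertex has height $-1$. The hexagon associated with a
triangle $(x_1,x_2,x_3)$ has the vertices $x_i\tri x_j$, for $i\ne j$, and its
sides in $K^+$ join $x_i\tri x_j$ to $x_j\tri x_i$. So the cocycle condition
is that
\begin{equation}\label{hexagon}
\sum_{i\in\ZZ/3}\big(g(x_i\tri x_{i+1})-g(x_{i+1}\tri x_i)\big)=0
\end{equation}
for each triangle. We must show that the space of solutions has dimension at
most three. It is stable under $\rho$, so we may suppose that
$g(\xi x)=\nu g(x)$ for some complex number $\nu$ with $\nu^5=1$. Let
$g_k=g(\om^k)$. For $T_1$, $T_2$ and $T_5$, equation (\ref{hexagon}) reads
\begin{eqnarray*}
(g_2-g_1)(\nu^2-\nu^3)-g_1(\nu-\nu^4) &=& 0,\\
(g_2-g_0)(\nu^2-\nu^3)+g_2(\nu-\nu^4) &=& 0,\\
g(0)+g_0(-1+\nu^3-\nu^4)+g_2\nu^3-g_1\nu &=& 0.
\end{eqnarray*}
If $\nu=1$, the last equation is a nontrivial condition on the four unknowns,
which leaves at most three dimensions. If $\nu\ne 1$, then $g(0)=0$, and the
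real number $p=\nu+\nu^4$ satisfies $p(1+p)=1$. The first two equations give
$g_2=p^2g_0$ and $g_1=p^4g_0$, and the third one becomes
$$(-1+\nu^3-\nu^4+p^2\nu^3-p^4\nu)\,g_0=0.$$
Since $\nu^2+\nu^3=-1-p$ and $p^5=5p-3$, the real part of the first factor is
$-4p\ne 0$. Hence $g=0$, and we conclude that $b_1(\Sigma)=0$.

By duality, $H_3(\Sigma,\partial\Sigma;\QQ)=0$, and the exact sequence of the
pair gives the description of $H_3(\Sigma,\QQ)$. Finally (\ref{euler}) implies
that $b_2(\Sigma)=4$.
\end{proof}

\subsection*{The monodromy}

\begin{prop}\label{eigen}
On $H_2(Y,\QQ)$ the isometry $\rho$ acts trivially, and the eigenvalues of
$\tau$ are the four numbers $\pm 1\pm\sqrt 2$.
\end{prop}

\begin{proof}
Consider the quotient of the rational chain complex of $C'$ by the relations
$\rho=1$ and $\iota=-1$. It is a direct summand, and a complex of
$\QQ[t,t^{-1}]$-modules, where $t$ acts as $\tau$. Denote its second homology
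by $E$. Each element of $V$ is fixed by a reflection of $D$, so the complex
vanishes in degree one. Hence $E$ is generated by the squares, with relations
given by the $3$-cubes. Over $\QQ[t,t^{-1}]$ we only need those whose lowest
vertex has height $-1$.

Write $[x,y]$ for the oriented square at this height that corresponds to the
edge $(x,y)$ of an ascending link. We have
$$[\xi x,\xi y]=[x,y],\qquad [\bar x,\bar y]=[y,x]=-[x,y].$$
So $[0,\om^2]=[\om,1]=0$, and the five other orbits of edges give free
generators
$$a=[\om^2,\om^2\xi],\quad b=[1,\xi],\quad c=[1,\xi^2],\quad
d=[\om,\xi^2],\quad e=[\om,\om\xi^2]$$
of the chains of degree two. The three upper faces of a $3$-cube have their
lowest vertex at height $0$, and $\tau^{-1}$ brings them back to height $-1$
by squaring the labels. So the triangle $(x_1,x_2,x_3)$ gives the relation
$$\sum_{i\in\ZZ/3}[x_i,x_{i+1}]=
t\sum_{i\in\ZZ/3}\big[(x_i\tri x_{i+1})^2,\,(x_i\tri x_{i+2})^2\big].$$
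From the table for $\tri$ we obtain the complete list of relations, where the
terms are written in the order $i=1,2,3$:
$$\begin{array}{lrcl}
T_1:\qquad & 0+a+0 &=& t\,(e+a+a),\\
T_2: & b+b-c &=& t\,(d+e+d),\\
T_3: & c+c+b &=& t\,(0-c+0),\\
T_4: & d+b+d &=& t\,(a-e-e),\\
T_5: & 0+c-d &=& t\,(0-b+d),\\
T_6: & e+0-d &=& t\,(a+0-d).
\end{array}$$
Now consider these relations as linear equations in five real unknowns,
depending on a real parameter $t$. One checks by substitution that they have
the nonzero solutions
$$(a,b,c,d,e)=\left\{\begin{array}{ll}
(-1,\;-2-t,\;1,\;2-2t,\;4-t)\quad & {\rm if}\ t^2=1+2t,\\[1mm]
(1,\;t^3,\;-t^4,\;0,\;t) & {\rm if}\ t^2=1-2t.
\end{array}\right.$$
Each solution is a linear form on $E\otimes\RR$, which is an eigenvector of
the transpose of $\tau$ with eigenvalue $t$. This gives the four distinct
eigenvalues $\pm 1\pm\sqrt 2$. But $E$ is a direct summand of $H_2(Y,\QQ)$,
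whose dimension is four by Proposition \ref{betti}. So the two spaces
coincide.
\end{proof}

We can now determine the rational homology of our manifolds.

\begin{theo}\label{knot}
For every $m\ge 1$, the fibration $M_m\to S^1$ induces an isomorphism in
rational homology.

If $m$ is even, there is a closed smooth rational homology five-sphere $Z_m$,
containing a smoothly embedded copy of the Hantzsche--Wendt manifold, whose
complement is diffeomorphic to the fibered hyperbolic manifold $M_m$.
\end{theo}

\begin{proof}
By the Wang sequence, it is enough for the first claim to check that
$\rho\varphi^m$ has no nonzero fixed vector in $H_k(Y,\QQ)$ for $k>0$. By
Proposition \ref{betti}, only $k=2$ and $k=3$ have to be considered. On $H_2$,
Proposition \ref{eigen} shows that the square of $\rho\varphi^m$ acts as
$\tau^{4m}$, and that no eigenvalue of $\tau$ is a root of unity. On $H_3$,
the isometry $\rho\varphi^m$ permutes cyclically five generators with sum
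zero, since it preserves the orientation of $Y$ and the direction of
increasing height. So its eigenvalues there are the primitive fifth roots of
unity.

If $m$ is even, then $\partial\bar M_m=B\times S^1$, and we let
$Z_m=\bar M_m\cup(B\times D^2)$. This is a closed orientable manifold, and the
complement of $B\times 0$ is diffeomorphic to $M_m$. Since $B$ is a rational
homology three-sphere, the rational homology of the pair $(Z_m,\bar M_m)$ is
one-dimensional in degrees $2$ and $5$, and zero otherwise. In degree two it
is generated by the disc $D^2$. The boundary of this disc corresponds to the
deck transformation $(\rho\varphi^m)^5$, so it has degree five over the base
circle, and generates $H_1(\bar M_m,\QQ)$. The exact sequence of the pair then
shows that $H_k(Z_m,\QQ)=0$ for $1\le k\le 4$.
\end{proof}

\noindent{\it Remark}. The same degree computation shows that $H_1(Z_m,\ZZ)$
maps onto $\ZZ/5$. This reflects the fact that the fiber has five boundary
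components. We do not know whether a hyperbolic five-manifold can have a fiber
with connected nonempty boundary.

\end{document}
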